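\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Tri}{\mathsf B}
\newcommand{\Ball}{\mathbb B}
\newcommand{\U}{\mathsf U}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Diffeomorphism groups and the Novikov conjecture]{Locally Discrete Groups of Diffeomorphisms and the Novikov Conjecture}
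\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K56, 58D05; Secondary 37C85, 46L55, 20P05}
\keywords{Novikov conjecture, diffeomorphism group, Connes fibration, exact group, random group}

\begin{document}
\begin{abstract}
Let $\Gamma$ be a countable group of diffeomorphisms of a closed manifold. We prove that $\Gamma$ is exact if it is locally discrete at a single point, and that it embeds coarsely into Hilbert space if it is discrete almost everywhere. In both cases the Baum--Connes assembly map with coefficients is injective, and the Novikov conjecture holds. A cutoff in the fibers of the Connes fibration absorbs the linear part of the action. A transverse rescaling makes the nonlinear part small, and a random tree of jets absorbs it. The result is a function of positive type whose support consists of locally bounded diffeomorphisms. In an appendix we show that Gromov's random groups in the graph model act on closed manifolds only through a group of order at most two.
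\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\Gamma$ be a countable group, let $V$ be a closed oriented manifold, and let $u:V\to B\Gamma$ be a continuous map. The Novikov conjecture for $\Gamma$ asserts that the higher signatures
\[
 \langle L(V)\cup u^*\alpha,[V]\rangle,\qquad \alpha\in H^*(B\Gamma;\mathbb Q),
\]
are invariant under orientation-preserving homotopy equivalences. The model for our result is a theorem of Kasparov.
\begin{theorem}[\cite{Kas88}]
The Novikov conjecture holds for every discrete subgroup of a connected Lie group.
\end{theorem}
Guentner, Higson and Weinberger later removed the discreteness assumption by arithmetic methods \cite{GHW05}. Their proof passes through the following property.
\begin{definition}[{\cite[Proposition~2.5]{Ana02}, \cite{Oza00}}]\label{def:amenable}
Let $\Gamma$ act on a compact space $Y$. A function $\psi:\Gamma\times Y\to\R$ is of \emph{positive type} if, for every $y$, the kernel $(\gamma,\delta)\mapsto\psi(\gamma\delta^{-1},\delta y)$ is symmetric and positive semidefinite. The action is \emph{amenable} if, for every finite $S\subset\Gamma$ and every $\eta>0$, some continuous compactly supported $\psi$ of positive type satisfies $|1-\psi|\leq\eta$ on $S\times Y$. The group is \emph{exact} if it acts amenably on a nonempty compact space.
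\end{definition}
\begin{theorem}[\cite{Yu00,HR00,Hig00,STY02}]\label{thm:sty}
A countable exact group embeds coarsely into Hilbert space. If a countable group $\Gamma$ embeds coarsely into Hilbert space, then the assembly map
\[
 K_*^\Gamma(\underline E\Gamma;A)\longrightarrow K_*(A\rtimes_r\Gamma)
\]
is injective for every separable $\Gamma$-$C^*$-algebra $A$. In particular, the Novikov conjecture holds for $\Gamma$.
\end{theorem}
The problem considered here is to replace the Lie group by the group $\Diff(M)$ of $C^\infty$ diffeomorphisms of a closed manifold $M$. Connes treated the Gelfand--Fuchs classes of such groups by passing to the bundle of Euclidean metrics on $TM$ \cite{Con86}. For arbitrary cohomology classes, Gong, Wu and Yu proved the following.
\begin{theorem}[\cite{GWY21}]\label{thm:gwy}
Let a countable group $\Gamma\subset\Diff(M)$ preserve a smooth volume. If $\int_M(\log\norm{D\gamma})^2$ tends to infinity as $\gamma$ leaves the finite subsets of $\Gamma$, then the Novikov conjecture holds for $\Gamma$.
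\end{theorem}
Gong, Wu, Xie and Yu removed the invariant volume under an analogous properness condition \cite{GWXY23}. Both papers obtain rational injectivity, and both measure discreteness by the size of the first derivative. This misses much of the discreteness that occurs in dynamics. For a cocompact Fuchsian group acting on the circle, for example, infinitely many elements have derivative comparable to one at any given point.

\subsection{The main theorem}
We work with the local notion of discreteness used in the study of group actions and foliations; see \cite{Ghy93,Der13,DKN18}. We also use a measured version of it.
\begin{definition}\label{def:discrete}
Let $\Gamma\subset\Diff(M)$ be countable, and let $r\geq1$ be an integer.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item Let $X_r$ be the set of $x\in M$ such that no sequence of distinct elements of $\Gamma$ converges to the identity, in the $C^r$ topology, on a neighborhood of $x$. This set is closed and invariant. We call $\Gamma$ \emph{locally discrete at $x$} if $x\in X_r$ for some $r$.
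\item A set of diffeomorphisms $a$ is \emph{$C^r$-bounded on} an open set $O$ if $(Da)^{-1}$ and the derivatives of $a$ of order at most $r$ are uniformly bounded on each compact subset of $O$.
\item Let $\mu$ be a Borel probability measure on $M$. We call $\Gamma$ \emph{discrete $\mu$-almost everywhere} if the following holds for some $r$: for every $\nu$ in the weak closure of the orbit $\Gamma\mu$, no infinite subset of $\Gamma$ is $C^r$-bounded on an open set of full $\nu$-measure.
\end{enumerate}
\end{definition}
Let $\pi:Y\to M$ be the bundle of oriented complete flags in $TM$.
\begin{theorem}\label{thm:main}
Let $\Gamma$ be a countable group of diffeomorphisms of a closed manifold $M$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item The action of $\Gamma$ on $\pi^{-1}(X_r)$ is amenable for every $r$. Hence $\Gamma$ is exact if it is locally discrete at one point.
\item If $\Gamma$ is discrete $\mu$-almost everywhere for some $\mu$, then it embeds coarsely into Hilbert space.
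\end{enumerate}
Under either discreteness hypothesis, the assembly map with coefficients is injective and the Novikov conjecture holds for $\Gamma$.
\end{theorem}
No invariant measure, finite generation, or growth of derivatives is assumed. In dimension one, part (i) says that an orientation-preserving group with $X_1=S^1$ acts amenably on the circle. This is a topological counterpart of Deroin's identification of the circle with a Poisson boundary \cite{Der13}. The hypotheses are often easy to check.
\begin{corollary}\label{cor:examples}
A countable group $\Gamma\subset\Diff(M)$ is exact in each of the following cases.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item It acts properly discontinuously on a nonempty invariant open set.
\item It has a mixing invariant probability measure which is not a Dirac mass.
\item It has bounded exponent, and $M$ is connected.
\end{enumerate}
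It embeds coarsely into Hilbert space if it preserves a probability measure $\mu$ and no sequence of distinct elements converges to the identity in $\mu$-measure.
\end{corollary}
\begin{remark}
We do not settle the Novikov conjecture for all countable subgroups of $\Diff(M)$, nor for all subgroups that are discrete in the global $C^\infty$ topology. Theorem~\ref{thm:main} also does not formally contain Theorem~\ref{thm:gwy}, since the integrals there may diverge through concentration on sets of vanishing measure. When the functions $\log\norm{D\gamma}$ are unbounded in measure on every infinite subset of $\Gamma$, part (ii) applies and strengthens the conclusion to coarse embeddability.
\end{remark}
The standard non-exact groups are Gromov's random groups in the graph model \cite{Gro03}. By Theorem~\ref{thm:main}, they have no locally discrete action. For these groups a separate elementary argument removes the discreteness hypothesis: Theorem~\ref{thm:random} shows that all their $C^1$ actions on closed manifolds factor through a group of order at most two. This proves, in the graph model, Gromov's conjecture that random groups do not act on compact manifolds \cite{Fis11,FS08}. Fisher and Silberman proved a volume-preserving version \cite{FS08}.

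\subsection{Strategy of the proof}
Our argument resembles the mechanism by which Su and Yi \cite{SY25}, following Connes \cite{Con86} and Zhang \cite{Zha17}, prove that leafwise positive scalar curvature kills the Rosenberg index. They compensate for the lack of an invariant transverse metric by working on the Connes fibration. They first fix a fiber radius so large that cutoff errors are small. Only then do they multiply the transverse metric by $\varepsilon^{-2}$, which makes the remaining errors small on the chosen compact region.

We make two analogous choices in the same order. Our goal is a function of positive type, so no Dirac operator is needed. A flag gives a cutoff on the Connes fiber that is almost invariant under the derivative. After rescaling, a given finite set of diffeomorphisms is close to the identity in the charts attached to the support of this cutoff.

To each chart we then attach a probability measure on countable families of jets. It changes little in total variation when the chart is perturbed, yet a single sample controls the derivative on a whole ball. Averaging over the cutoff gives almost equivariant measures, and the inner products of their square roots form the required function. Discreteness enters only at the end, to make the support compact.

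Quasi-invariant measures on spaces of diffeomorphisms are due to Shavgulidze \cite{Sha88}. Our tree of jets is an elementary substitute, based on Kakutani's criterion \cite{Kak48}, with the estimate that we need. The production of almost invariant vectors by zooming in goes back to Zimmer \cite{Zim91}. In a related direction, the recent preprint \cite{PT26} obtains smooth invariant metrics from measurable ones for actions of groups with property~(T). We do not use these last results or Shavgulidze's theorem.

\subsection{Organization of the paper}
Section~\ref{sec:setup} describes the fiber cutoff and the rescaled charts. Section~\ref{sec:measure} contains an estimate for product measures, which Section~\ref{sec:jets} applies to the tree of jets. Section~\ref{sec:localization} constructs the functions of positive type. Section~\ref{sec:mainproof} deduces the main theorem and its corollary. Appendix~\ref{sec:random} treats random groups.

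\section{Geometric setup}\label{sec:setup}
A diffeomorphism fails to preserve a system of normal coordinates in two ways: its derivative is not orthogonal, and it is not linear. We prepare one tool for each failure. Fix a Riemannian metric $g$ on $M$, and let $n=\dim M\geq1$.

\subsection{The Connes fibration and the fiber cutoff}
Let $\Fr(M)$ be the bundle of linear isomorphisms $e:\R^n\to T_xM$. A diffeomorphism $a$ acts on it by $ae=Da\circ e$. The Connes fibration is $\M=\Fr(M)/O(n)$. Its fiber over $x$ is the space of Euclidean metrics on $T_xM$, and $g$ is a section.

Let $\Tri\subset GL(n,\R)$ be the group of upper triangular matrices with positive diagonal, with left Haar measure $\mathrm db$. The flag bundle is the closed manifold $Y=\Fr(M)/\Tri$. By the Gram--Schmidt process, each $y\in Y$ has a unique $g$-orthonormal representative $e(y)$. The map $b\mapsto e(y)b\,O(n)$ identifies $\Tri$ with the Connes fiber over $\pi(y)$. In these coordinates a diffeomorphism acts by a left translation:
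\begin{equation}\label{eq:cocycle}
 a\,e(y)=e(ay)\,c(a,y),\qquad c(a,y)\in\Tri .
\end{equation}
\begin{lemma}\label{lem:cutoff}
For every finite $S\subset\Diff(M)$ and $\eta>0$, there is a nonnegative $f\in C_c(\Tri)$ of integral one such that
\[
 \int_\Tri\bigl|f(c(s,y)^{-1}b)-f(b)\bigr|\dd b\leq\eta,\qquad s\in S,\ y\in Y.
\]
\end{lemma}
\begin{proof}
The set $c(S\times Y)$ is compact, and $\Tri$ is solvable, hence amenable. The assertion is Reiter's property \cite[Theorem~G.3.1]{BHV08}, combined with the density of $C_c(\Tri)$ in $L^1(\Tri)$.
\end{proof}

\subsection{Rescaled charts}
Fix $d=2n+7$. Let $\Ball_t\subset\R^n$ be the closed ball of radius $t$ about the origin, and put
\[
 \norm h_t=\max_{0\leq i\leq d+1}\ \sup_{\Ball_t}|D^ih|.
\]
For a frame $e$ at $x$ and $\varepsilon>0$, define
\[
 \phi_{e,\varepsilon}(u)=\exp_x(\varepsilon\,eu),\qquad u\in\R^n.
\]
If $z\in\M$ is the metric defined by $e$, then $D\phi_{e,\varepsilon}(0)$ is an isometry onto $(T_xM,\varepsilon^{-2}z)$.
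\begin{lemma}\label{lem:rescale}
Let $K\subset\Fr(M)$ be compact and $S\subset\Diff(M)$ finite. There are $C,\varepsilon_0>0$ such that, for $e\in K$, $s\in S$ and $\varepsilon\leq\varepsilon_0$, the map $\phi_{e,\varepsilon}$ embeds $\Ball_2$, and
\[
 s\circ\phi_{e,\varepsilon}=\phi_{se,\varepsilon}\circ h\quad\text{on }\Ball_1
\]
for a smooth map $h$ with $\norm{h-\id}_1\leq C\varepsilon$.
\end{lemma}
\begin{proof}
The maps $H(u)=(se)^{-1}\exp_{sx}^{-1}\bigl(s(\exp_x eu)\bigr)$ are defined on a common ball about the origin. Their derivatives of each order are uniformly bounded there. They satisfy $H(0)=0$ and $DH(0)=I$. Take $h(u)=\varepsilon^{-1}H(\varepsilon u)$ and apply Taylor's formula.
\end{proof}

\subsection{Regular sets and prolongation}
For $a\in\Diff(M)$, let $\Reg_{N,r}(a)$ be the set of $x\in M$ such that
\[
 \norm{(Da)^{-1}}\leq N,\qquad |\nabla^iDa|\leq N\quad(0\leq i<r)
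\]
throughout the open ball $B(x,1/N)$. This set is closed.

The following construction reduces higher derivatives to first derivatives. Let $M'$ be the bundle of rays in $TM\oplus\R$, with any Riemannian metric. It is a closed manifold containing $TM$ as an open subset. Each $a$ induces a diffeomorphism $a'$ of $M'$, and $a\mapsto a'$ is a homomorphism. Let $\sigma:M\to M'$ be the zero section of $TM$, and let $Y'$ be the flag bundle of $M'$.
\begin{lemma}\label{lem:prolong}
The map $\sigma$ lifts to a continuous equivariant map $Y\to Y'$. For all $N,r$ there is $N'$, independent of $a$ and $x$, such that $\sigma(x)\in\Reg_{N,r}(a')$ implies $x\in\Reg_{N',r+1}(a)$.
\end{lemma}
\begin{proof}
Along the zero section we have $TM'=TM\oplus TM$ and $Da'=Da\oplus Da$. Thus $e\mapsto e\oplus e$ is equivariant. It descends to flags because $b\oplus b$ is upper triangular with positive diagonal whenever $b$ is.

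In a fixed finite atlas, $a'(x,v)=(a(x),Da(x)v)$. Bounds for $r$ derivatives of this map on a ball about $(x,0)$ bound $r+1$ derivatives of $a$ on a smaller ball about $x$. The bound for $(Da)^{-1}$ is read off along the zero section.
\end{proof}

\section{Estimates for product measures}\label{sec:measure}
We will perturb infinitely many random variables at once. This section shows that the total effect is controlled by the sum of the squares of the individual perturbations.

For probability measures $P,P'$ on the same space, let $\norm{P-P'}$ be the total mass of $|P-P'|$. Their Hellinger affinity is
\[
 \rho(P,P')=\int\sqrt{\frac{\mathrm dP}{\mathrm dm}\,\frac{\mathrm dP'}{\mathrm dm}}\dd m,
\]
where $m$ is any finite measure dominating both. It is a positive semidefinite kernel, it is preserved by Borel isomorphisms, and it vanishes exactly for mutually singular measures. We use the elementary inequalities
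\begin{equation}\label{eq:hellinger}
 2\bigl(1-\rho(P,P')\bigr)\leq\norm{P-P'}\leq\sqrt{8\bigl(1-\rho(P,P')\bigr)}.
\end{equation}
The left side is the squared $L^2$ distance between the square roots of the densities. Hence $\rho$ is jointly norm-continuous.

Let $E$ be a finite-dimensional Euclidean space with closed unit ball $\U$. Fix a smooth $\chi\geq0$ supported in $\frac12\U$ with $\int\chi^2=1$, and put $\lambda=\chi^2\,\mathrm d\xi$.
\begin{lemma}\label{lem:triangular}
Let $\Theta:\U^{\mathbb N}\to E^{\mathbb N}$ have $C^1$ components of the form $\Theta_j(\xi_1,\ldots,\xi_j)$. Suppose that, for all values of the earlier variables,
\[
 \norm{\Theta_j(\xi_1,\ldots,\xi_{j-1},\cdot)-\id}_{C^1(\U)}\leq a_j\leq\tfrac14.
\]
Then $\norm{\Theta_*\lambda^{\mathbb N}-\lambda^{\mathbb N}}\leq C\bigl(\sum_ja_j^2\bigr)^{1/2}$, where $C$ depends only on $E$ and $\chi$.
\end{lemma}
\begin{proof}
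First let $\theta:\U\to E$ satisfy $\norm{\theta-\id}_{C^1}\leq a\leq\frac14$. It is injective, and its image contains $\frac12\U$ by the contraction principle. Therefore
\[
 \chi_\theta=(\chi\circ\theta)(\det D\theta)^{1/2}
\]
has norm one in $L^2(\U)$. Since $|\chi_\theta-\chi|\leq Ca$, we obtain
\begin{equation}\label{eq:onestep}
 \int_\U\chi\chi_\theta=1-\tfrac12\norm{\chi_\theta-\chi}_{L^2(\U)}^2\geq1-Ca^2.
\end{equation}

The first $m$ components of $\Theta$ form an injective map on $\U^m$ with block triangular derivative. By a change of variables, the affinity of $\lambda^m$ with its image is
\[
 \int_{\U^m}\prod_{j=1}^m\chi(\xi_j)\,
 \chi_{\Theta_j(\xi_1,\ldots,\xi_{j-1},\cdot)}(\xi_j)\dd\xi.
\]
Integrate in the order $\xi_m,\ldots,\xi_1$ and use \eqref{eq:onestep}. All factors are nonnegative, so the result is at least
\[
 \prod_j\max(0,1-Ca_j^2)\geq1-C\sum_ja_j^2.
\]
Now apply \eqref{eq:hellinger}. The total variation distance on the infinite product is the supremum of the distances between the finite marginals.
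\end{proof}

\section{A random tree of jets}\label{sec:jets}
We construct the Euclidean model measure. Each jet in the tree produces its children by Taylor expansion at nearby points, with a small random error. A smooth change of coordinates does not commute with this operation. The discrepancy, however, is much smaller than the random error and can be absorbed into it.

\subsection{The construction}
Let $\Pol$ be the space of polynomial maps $\R^n\to\R^n$ of degree at most $d$. Give it a Euclidean structure, and take $\U$ and $\lambda$ as in Section~\ref{sec:measure}. Write $Jh\in\Pol$ for the Taylor polynomial of $h$ at the origin. A smooth map $h$ defined near $q(0)$ acts on $q\in\Pol$ by $h\cdot q=J(h\circ q)$.

Let $r_0>0$ be small, and define $r_{k+1}=r_k^2$. Choose an $r_k/8$-dense subset $Z_k\subset\Ball_1$ with $|Z_k|\leq r_k^{-n-1}$; this is possible if $r_0\leq17^{-n}$. Put
\[
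 T_0=\{\varnothing\},\qquad T_k=Z_0\times\cdots\times Z_{k-1},\qquad T=\bigcup_{k\geq1}T_k.
\]
Since $r_0r_1\cdots r_k\geq r_k^2$, we have
\begin{equation}\label{eq:count}
 |T_{k+1}|\leq r_k^{-2n-2}.
\end{equation}
For $z\in Z_k$ and $q,\xi\in\Pol$, define
\[
 \tau_{z,\xi}(u)=z+u+r_k^2\,\xi(u),\qquad
 F_{k,z}(q,\xi)=J\bigl[w\mapsto q\bigl(r_k\,\tau_{z,\xi}(w/r_k)\bigr)\bigr].
\]
Given $(\xi_v)\in\Pol^T$, set
\[
 q_\varnothing=\id,\qquad q_{vz}=F_{k,z}(q_v,\xi_{vz})\quad(v\in T_k,\ z\in Z_k).
\]
This defines a continuous map $\Psi:\Pol^T\to\Pol^T$, $(\xi_v)_{v\in T}\mapsto(q_v)_{v\in T}$. The model measure is
\[
 P=\Psi_*\lambda^T.
\]

\subsection{Geometry of a sample}
For $v\in T_k$ with $k\geq1$, let
\[
 Q_v(u)=r_{k-1}^{-1}\bigl(q_v(r_{k-1}u)-q_v(0)\bigr).
\]
This is $q_v$ viewed at the scale of its parent.
\begin{lemma}\label{lem:sample}
If $r_0$ is sufficiently small, the following hold for every $(\xi_v)\in\U^T$.
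\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item $\norm{Q_v-\id}_3\leq\frac14$ for all $v\in T$. In particular, $|Dq_v(0)-I|\leq\frac14$.
\item $|q_v(0)|\leq4r_0$ for all $v\in T$.
\item The closure of $\{q_v(0):v\in T\}$ contains $\Ball_{r_0/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in T_k$, put $A_v=Dq_v(0)$ and
\[
 \widehat Q_v(u)=r_k^{-1}\bigl(q_v(r_ku)-q_v(0)\bigr).
\]
At the root, $\widehat Q_v=\id$. For $k\geq1$ we have $\widehat Q_v(u)=t^{-1}Q_v(tu)$, where $t=r_k/r_{k-1}=r_k^{1/2}$.

We prove (1) by induction on the level. If it holds for $v$, or if $v$ is the root, then
\[
 \norm{\widehat Q_v-A_v}_3\leq Cr_k^{1/2}.
\]
With $\tau=\tau_{z,\xi_{vz}}$, the definition of the children gives
\[
 Q_{vz}=J(\widehat Q_v\circ\tau)-\widehat Q_v(\tau(0)).
\]
The linear part $A_v$ of $\widehat Q_v$ contributes $A_v+r_k^2A_v(\xi_{vz}-\xi_{vz}(0))$. The remainder contributes $O(r_k^{1/2})$, because $\tau$ has bounded coefficients. Thus
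\[
 \norm{Q_{vz}-A_v}_3\leq C_1r_k^{1/2},\qquad |A_{vz}-A_v|\leq C_1r_k^{1/2},
\]
with $C_1$ independent of $r_0$ and $k$. Summing along the branch gives
\[
 \norm{Q_{vz}-\id}_3\leq3C_1\sum_{j\geq0}r_j^{1/2}.
\]
This is at most $\frac14$ when $r_0$ is small.

It follows that $|D\widehat Q_v-I|\leq\frac14$ on $\Ball_3$. Decrease $r_0$ so that $r_k^2|\xi(0)|\leq r_k/8$ for $\xi\in\U$. Then $|\tau(0)|\leq\frac98$ and
\[
 |q_{vz}(0)-q_v(0)|=r_k|\widehat Q_v(\tau(0))|\leq2r_k.
\]
Since $\sum r_k\leq2r_0$, this proves (2).

For (3), suppose that $|p-q_v(0)|\leq r_k/2$ for some $v\in T_k$. The set $\widehat Q_v(\Ball_1)$ contains $\Ball_{3/4}$, so $p=q_v(0)+r_k\widehat Q_v(u)$ with $u\in\Ball_1$. Choose $z\in Z_k$ with $|z-u|\leq r_k/8$. Then $|\tau(0)-u|\leq r_k/4$, and
\[
 |p-q_{vz}(0)|\leq\tfrac54\,r_k\cdot\tfrac14\,r_k\leq r_{k+1}/2.
\]
Starting at the root, we obtain a branch converging to any given $p\in\Ball_{r_0/2}$.
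\end{proof}
From now on $r_0$ is fixed, and constants may depend on it.

\subsection{Almost invariance}
By Lemma~\ref{lem:sample}(2), a smooth map $h:\Ball_1\to\R^n$ acts coordinatewise on $P$-almost every sample. Hence $h_*P$ is defined.
\begin{proposition}\label{prop:quasi}
There are $C,\delta_0>0$ such that
\[
 \norm{h_*P-P}\leq C\norm{h-\id}_1\qquad\text{whenever }\norm{h-\id}_1\leq\delta_0.
\]
\end{proposition}
\begin{proof}
Put $\delta=\norm{h-\id}_1$. We express the action of $h$ as a triangular transformation of the variables $\xi_v$. Fix $(\xi_v)\in\U^T$. Set $\widetilde q_\varnothing=\id$ and $\widetilde q_v=h\cdot q_v$ for $v\in T$.

\emph{Step 1: the truncation error.}
We claim that for each $v\in T_k$ there is a smooth map $\kappa_v:\Ball_2\to\R^n$ with
\begin{equation}\label{eq:kappa}
 h\bigl(q_v(r_ku)\bigr)=\widetilde q_v\bigl(r_k(u+\kappa_v(u))\bigr),
 \qquad\norm{\kappa_v}_2\leq C\delta\,r_k^{d/2}.
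\end{equation}
For fixed $h$ and $k$, it depends only on $q_v$, and does so smoothly. At the root, take $\kappa_\varnothing(u)=r_0^{-1}h(r_0u)-u$.

Let $k\geq1$, and write $p=q_v(0)$ and $Q=Q_v$. The map
\[
 H(u)=r_{k-1}^{-1}\bigl(h(p+r_{k-1}u)-h(p)\bigr)
\]
is defined on $\Ball_4$, since $8r_0\leq1$, and $\norm{H-\id}_4\leq4\delta$. Put $\widetilde Q=J(H\circ Q)$, so that $\widetilde q_v(r_{k-1}u)=h(p)+r_{k-1}\widetilde Q(u)$. Since $JQ=Q$, Lemma~\ref{lem:sample}(1) gives
\[
 \norm{H\circ Q-Q}_3+\norm{\widetilde Q-Q}_3\leq C\delta.
\]
For small $\delta_0$, both $H\circ Q$ and $\widetilde Q$ are therefore within $\frac12$ of the identity in $\norm\cdot_3$. In particular, both send $\Ball_1$ into $\Ball_{3/2}$. Moreover, $\widetilde Q$ is injective on $\Ball_3$, and its inverse $G$ is defined on $\Ball_2$. The derivatives of $G$ up to order $d+2$ are uniformly bounded, because $\widetilde Q$ is a polynomial with bounded coefficients and $|D\widetilde Q-I|\leq\frac12$.

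On $\Ball_1$, define
\[
 \Delta=G\circ H\circ Q-\id=G\circ(H\circ Q)-G\circ\widetilde Q.
\]
Then $\norm\Delta_1\leq C\delta$. Also $J\Delta=0$, since $H\circ Q$ and $\widetilde Q$ have the same $d$-jet. Taylor's formula gives
\[
 |D^i\Delta(u)|\leq C\delta|u|^{d+1-i},\qquad0\leq i\leq d+1.
\]
Set $\kappa_v(u)=t^{-1}\Delta(tu)$ with $t=r_k^{1/2}$. The last estimate gives $\norm{\kappa_v}_2\leq C\delta t^d$. The identity $H\circ Q=\widetilde Q\circ(\id+\Delta)$ gives the equation in \eqref{eq:kappa}.

\emph{Step 2: absorbing the error.}
For $z\in Z_k$ and $\xi\in\U$, define
\[
 \Theta_{vz}(\xi)=\xi+r_k^{-2}J(\kappa_v\circ\tau_{z,\xi}).
\]
Apart from $\xi$, this depends only on the variables attached to $v$ and its ancestors. The $d$-jet of a composition depends only on the $d$-jets of its factors, so \eqref{eq:kappa} yields
\[
 \widetilde q_{vz}=F_{k,z}\bigl(\widetilde q_v,\Theta_{vz}(\xi_{vz})\bigr).
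\]
By induction on the level,
\begin{equation}\label{eq:intertwine}
 h\cdot\Psi=\Psi\circ\Theta\qquad\text{on }\U^T.
\end{equation}

\emph{Step 3: summation.}
The coefficients of $J(\kappa_v\circ\tau_{z,\xi})$ are linear in the derivatives $D^i\kappa_v(\tau_{z,\xi}(0))$, $i\leq d$, with factors polynomial in the coefficients of $\tau_{z,\xi}$. One differentiation in $\xi$ uses at most one more derivative of $\kappa_v$. Hence
\[
 \norm{\Theta_{vz}-\id}_{C^1(\U)}\leq a_{vz}:=C\delta\,r_k^{d/2-2}.
\]
These numbers are at most $\frac14$ when $\delta_0$ is small. By \eqref{eq:count} and the choice $d=2n+7$,
\[
 \sum_{v\in T}a_v^2\leq C\delta^2\sum_{k\geq0}r_k^{\,d-4-2n-2}=C\delta^2\sum_{k\geq0}r_k.
\]
Enumerate $T$ level by level. Lemma~\ref{lem:triangular} gives $\norm{\Theta_*\lambda^T-\lambda^T}\leq C\delta$. Pushing forward by $\Psi$ does not increase this norm, so \eqref{eq:intertwine} completes the proof.
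\end{proof}

\section{Localization on the Connes fibration}\label{sec:localization}
We now transport the model measure by the rescaled charts and average it over the fiber cutoff. The outcome concerns the whole diffeomorphism group and involves no discreteness assumption.
\begin{proposition}\label{prop:localization}
Let $S\subset\Diff(M)$ be finite, and let $\eta>0$ and $r\geq1$. There are a number $N$ and a function $\psi:\Diff(M)\times Y\to[0,1]$ of positive type with the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item Each $\psi(a,\cdot)$ is continuous, and $\psi(\id,\cdot)=1$.
\item $\psi\geq1-\eta$ on $S\times Y$.
\item If $\psi(a,y)>0$, then $\pi(y)\in\Reg_{N,r}(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:prolong}, a function for $(M',r)$ pulls back to one for $(M,r+1)$. It therefore suffices to treat $r=1$ on all closed manifolds.

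\emph{Choice of parameters.}
First choose $f$ by Lemma~\ref{lem:cutoff}. The set
\[
 K=\{e(y)b:y\in Y,\ b\in\operatorname{supp}f\}
\]
is compact; its image in $\M$ lies within a fixed fiber distance of $g$. Next take $\varepsilon\leq\varepsilon_0$ as in Lemma~\ref{lem:rescale}.

Let $\mathcal J$ be the manifold of $d$-jets at the origin of smooth maps $\R^n\to M$. The group $\Diff(M)$ acts on $\Omega=\mathcal J^T$ by composition in each coordinate. For any frame $e$, put $P_e=(\phi_{e,\varepsilon})_*P$. By Lemma~\ref{lem:rescale} and Proposition~\ref{prop:quasi}, we may fix $\varepsilon$ so small that
\begin{equation}\label{eq:frameequiv}
 \norm{s_*P_e-P_{se}}\leq\eta,\qquad s\in S,\ e\in K.
\end{equation}
If $e'\to e$ in $K$, then $\phi_{e',\varepsilon}=\phi_{e,\varepsilon}\circ h$ on $\Ball_1$ with $\norm{h-\id}_1\to0$. Thus $e\mapsto P_e$ is norm-continuous on $K$.

\emph{The function of positive type.}
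Define
\[
 P_y=\int_\Tri P_{e(y)b}\,f(b)\dd b,\qquad\psi(a,y)=\rho(a_*P_y,P_{ay}).
\]
The family $P_y$ is norm-continuous, which gives (1). The identity
\[
 \psi(\gamma\delta^{-1},\delta y)=\rho\bigl(\delta^{-1}_*P_{\delta y},\gamma^{-1}_*P_{\gamma y}\bigr)
\]
shows that $\psi$ is of positive type.

\emph{Almost equivariance.}
Let $s\in S$ and $c=c(s,y)$. By \eqref{eq:cocycle} and \eqref{eq:frameequiv}, the measure $s_*P_y$ is within $\eta$ of
\[
 \int_\Tri P_{e(sy)cb}\,f(b)\dd b=\int_\Tri P_{e(sy)b}\,f(c^{-1}b)\dd b.
\]
By the choice of $f$, this is within $\eta$ of $P_{sy}$. Hence $\norm{s_*P_y-P_{sy}}\leq2\eta$, and \eqref{eq:hellinger} gives (2).

\emph{The support.}
Let $K'\subset\Fr(M)$ be the compact set of frames
\[
 D\phi_{e,\varepsilon}(u)\,A,\qquad e\in K,\quad u\in\Ball_1,\quad|A-I|\leq\tfrac14.
\]
Choose $N$ so that $\norm{e_2e_1^{-1}}\leq N$ for all $e_1,e_2\in K'$. Increase it so that $\phi_{e,\varepsilon}(\Ball_{r_0/2})$ contains $B(x,1/N)$ whenever $e\in K$ is a frame at $x$.

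Let $\Omega_x\subset\Omega$ be the Borel set of families of jets satisfying two conditions: all their first derivatives lie in $K'$, and the closure of their base points contains $B(x,1/N)$. By Lemma~\ref{lem:sample}, $P_y(\Omega_{\pi(y)})=1$.

Suppose $\psi(a,y)>0$, and put $x=\pi(y)$. The measures $a_*P_y$ and $P_{ay}$ are not mutually singular, so some $\omega\in\Omega_x$ satisfies $a\omega\in\Omega_{ax}$. At each base point of $\omega$, the derivative $Da$ sends a frame of $K'$ to a frame of $K'$. Therefore $\norm{Da}\leq N$ and $\norm{(Da)^{-1}}\leq N$ at these points. By continuity the same bounds hold on $B(x,1/N)$. This is (3).
\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:sty}, it suffices to prove (i) and (ii).

\emph{Part (i).}
We claim that, for each $N$, only finitely many $a\in\Gamma$ satisfy $\Reg_{N,r+1}(a)\cap X_r\neq\varnothing$. Otherwise, by compactness of $X_r$, there are distinct $a_i\in\Gamma$ which are $C^{r+1}$-bounded on a ball about some $x\in X_r$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^r$ near $x$. The limit is a local diffeomorphism, since the maps $(Da_i)^{-1}$ are bounded. By the inverse function theorem, $a_j^{-1}a_i\to\id$ in $C^r$ on a smaller ball as $i,j\to\infty$. We can choose $j(i)>i$ so that the elements $a_{j(i)}^{-1}a_i$ are distinct. This contradicts $x\in X_r$.

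Apply Proposition~\ref{prop:localization} with $r+1$ in place of $r$. By the claim, the restriction of $\psi$ to $\Gamma\times\pi^{-1}(X_r)$ has compact support. Since $S$ and $\eta$ are arbitrary, the action is amenable.

\emph{Part (ii).}
Let $r$ be as in Definition~\ref{def:discrete}(c), and exhaust $\Gamma$ by finite sets $S_1\subset S_2\subset\cdots$. Let $\psi_k$ and $N_k$ be given by Proposition~\ref{prop:localization} for $(S_k,2^{-k},r)$. Choose a Borel section $y:M\to Y$, and define
\[
 \mathcal D(\gamma,\delta)=\sum_{k\geq1}\int_M\Bigl(1-\psi_k\bigl(\gamma\delta^{-1},\delta y(x)\bigr)\Bigr)\dd\mu(x).
\]
If $\gamma\delta^{-1}\in S_m$, then $\mathcal D(\gamma,\delta)\leq m$. The kernel $\mathcal D$ is symmetric, conditionally negative definite, and zero on the diagonal. Hence $\mathcal D(\gamma,\delta)=\norm{\Phi(\gamma)-\Phi(\delta)}^2$ for a map $\Phi$ from $\Gamma$ to a Hilbert space. To see that $\gamma\mapsto\Phi(\gamma^{-1})$ is a coarse embedding, it remains to show that a bound on $\mathcal D(\gamma,\delta)$ confines $\gamma\delta^{-1}$ to a finite set.

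Suppose instead that $\mathcal D(\gamma_i,\delta_i)\leq C$ and that the elements $a_i=\gamma_i\delta_i^{-1}$ are distinct. Put $\nu_i=(\delta_i)_*\mu$. Proposition~\ref{prop:localization}(3) gives
\[
 \sum_k\Bigl(1-\nu_i\bigl(\Reg_{N_k,r}(a_i)\bigr)\Bigr)\leq C.
\]
Pass to a subsequence along which $\nu_i\to\nu$ weakly and, for every $k$, the compact sets $\Reg_{N_k,r}(a_i)$ converge in the Hausdorff topology to a possibly empty set $R_k$. Applying weak convergence to closed neighborhoods of $R_k$ gives
\[
 \nu(R_k)\geq\limsup_i\nu_i\bigl(\Reg_{N_k,r}(a_i)\bigr).
\]
By Fatou's lemma, $\sum_k(1-\nu(R_k))\leq C$, so $\nu(R_k)\to1$.

Let $O_k$ be the open $1/(2N_k)$-neighborhood of $R_k$. Then $O=\bigcup_kO_k$ has full $\nu$-measure. For fixed $k$ and large $i$, every point of $O_k$ is at distance less than $1/N_k$ from $\Reg_{N_k,r}(a_i)$. Each compact subset of $O$ lies in a finite union of the $O_k$. Hence $\{a_i\}$ is $C^r$-bounded on $O$, contrary to the hypothesis.
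\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In case (1), every point of the open set belongs to $X_1$.

In case (2), let $\nu$ be the measure and $x\in\operatorname{supp}\nu$. Suppose that distinct $\gamma_i$ converge to the identity on a neighborhood $O$ of $x$. Shrink $O$ so that $\nu(O)<1$, and take a continuous $\varphi\geq0$ supported in $O$ with $\varphi(x)>0$. Then
\[
 \int\varphi\,(\varphi\circ\gamma_i)\dd\nu\longrightarrow\int\varphi^2\dd\nu>0.
\]
By mixing, the same limit equals $(\int\varphi\dd\nu)^2\leq\nu(O)\int\varphi^2\dd\nu$, a contradiction. Thus $x\in X_1$.

In case (3), let $m$ be the exponent, and let $\gamma$ be sufficiently $C^1$-close to the identity on a coordinate ball. On a smaller ball, $h=\frac1m\sum_{j=0}^{m-1}\gamma^j$ is injective. Since $h\circ\gamma=h$, the map $\gamma$ is the identity on an open set. Having finite order, it is an isometry of some metric on the connected manifold $M$, so it is trivial. Hence $X_1=M$.

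For the last assertion, suppose that distinct $a_i$ are $C^1$-bounded on an open set $O$ with $\mu(O)=1$. A subsequence converges pointwise on $O$. For $x\in O$, the maps $a_j^{-1}$ are uniformly Lipschitz on balls of a fixed radius about $a_jx$. Thus $a_j^{-1}a_ix\to x$ as $i,j\to\infty$. As above, this gives distinct elements converging to the identity in $\mu$-measure, which is excluded. Since $\Gamma\mu=\{\mu\}$, Theorem~\ref{thm:main}(ii) applies.
\end{proof}

\appendix
\section{Random groups}\label{sec:random}
This appendix is independent of the Connes fibration. It rests on a comparison of growth rates. Following a point through $k$ Lipschitz maps requires $O(k)$ digits of its position, whereas a ball of radius $k$ in the graph has exponentially many vertices.

Let $F$ be free on $m\geq2$ generators, and let $j\geq2$ be even. Let $G_i$ be finite connected graphs with all degrees at least three and with girth tending to infinity. Label each edge $e$ independently by a product $w(e)$ of $j$ independent letters, chosen uniformly among the generators and their inverses. Reversing an edge inverts its label. Let $\Gamma$ be the quotient of $F$ by the relations $w(e_t)\cdots w(e_1)$, one for each closed path $e_1,\ldots,e_t$ in each $G_i$. This is Gromov's graph model. For suitable expanders and large $j$, the group is infinite with positive probability \cite{Gro03,AD08}.

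Let $\Gamma^+\subset\Gamma$ be the image of the words of even length; its index is at most two. It is generated by the set $W$ of possible labels. This set contains $1$, and each of its elements occurs with probability at least $c=(2m)^{-j}$.
\begin{theorem}\label{thm:random}
Almost surely, every action of $\Gamma^+$ by $C^1$ diffeomorphisms of a closed manifold is trivial.
\end{theorem}
\begin{lemma}\label{lem:fixed}
Almost surely, every action of $\Gamma^+$ by Lipschitz maps on a nonempty compact subset $X$ of a Euclidean space has a fixed point.
\end{lemma}
\begin{proof}
Fix integers $N,L\geq1$ and a rational $\eta\in(0,1)$. By compactness and countability, it suffices to exclude actions for which $X\subset[0,1]^N$, every $w\in W$ is $L$-Lipschitz, and $\max_{w\in W}|wx-x|\geq\eta$ on $X$.

For an integer $k$, put $\delta=\eta(3L)^{-2k-1}/10$. Choose a $\delta$-dense set $Z\subset[0,1]^N$ with $\log|Z|=O(k)$. Fix $k$ so large that
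\[
 \theta:=|Z|^{2^{-k}}(1-c)^{1/2}<1.
\]
A \emph{table} is a family of maps $\bar w:Z\to Z$, $w\in W$, such that for each $p\in Z$ two of the points $\bar w(p)$ are more than $\eta/2$ apart. There are finitely many tables.

Consider a graph $G_i$ with $\ell$ vertices and girth greater than $2k$. Take as roots a maximal set of vertices at mutual distances greater than $2k$. The $k$-balls about the roots are disjoint, so there are at most $2^{-k}\ell$ roots. Choose a spanning forest with these roots and depth at most $2k$. At least $\ell/2$ edges lie outside the forest; orient them arbitrarily.

Fix a table and a point $p_u\in Z$ at each root $u$. Propagate these points away from the roots by $p_v=\overline{w(e)}(p_u)$ along each forest edge $e=(u,v)$. Call the data \emph{consistent} if
\[
 \bigl|\overline{w(e)}(p_u)-p_v\bigr|\leq\eta/4
\]
for every remaining edge $e=(u,v)$. Given the forest labels, each remaining edge has at least one forbidden label. By independence, the data are consistent with probability at most $(1-c)^{\ell/2}$. The probability that consistent data exist is therefore at most $\theta^\ell$ times the number of tables. This tends to zero as $i\to\infty$.

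On the other hand, an action as above gives consistent data on every such $G_i$. For $p\in Z$, choose a nearest point $p^*\in X$, and let $\bar w(p)$ be a point of $Z$ nearest to $wp^*$. This is a table, since $1\in W$ and $\eta-2\delta>\eta/2$. It satisfies
\[
 |\bar w(p)-wx|\leq2L|p-x|+\delta,\qquad x\in X.
\]
The relations of $\Gamma$ allow us to choose points $x_u\in X$ with $x_v=w(e)x_u$ for every edge $e=(u,v)$. At the roots, take $|p_u-x_u|\leq\delta$. At depth $t$ the error is then at most $(3L)^t\delta$. On a remaining edge the discrepancy is at most $(3L)^{2k+1}\delta+(3L)^{2k}\delta\leq\eta/4$. Hence such an action exists with probability zero.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:random}]
Assume the conclusion of Lemma~\ref{lem:fixed}. Applied to finite orbits, it shows that $\Gamma^+$ preserves each component of the manifold, so we may assume connectedness. Applied to rotations of the circle, it gives $\operatorname{Hom}(\Gamma^+,\R)=0$. Applied to the manifold, it gives a fixed point $x$.

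The derivative at $x$ defines an action on $GL(n,\R)/\Tri$, which also has a fixed point. The derivative representation is therefore conjugate into $\Tri$. This group has a subnormal series with all quotients isomorphic to $\R$, so the representation is trivial.

We conclude by Thurston's stability theorem \cite{Thu74}: if a finitely generated group with no nonzero homomorphism to $\R$ acts by $C^1$ diffeomorphisms of a connected manifold and fixes a point with trivial derivative, then it acts trivially.
\end{proof}

\end{document}
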